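\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left<#1\right>}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\gw}{\omega}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gl}{\lambda}
\newcommand{\gD}{\Delta}
\newcommand{\eps}{\epsilon}
\newcommand{\N}{\nabla}
\newcommand{\Nb}{\overline{\nabla}}
\newcommand{\LL}{\mathcal L}
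\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\Av}{\mathcal A}
\newcommand{\can}{\mathrm{can}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Pluriclosed flow on minimal K\"ahler manifolds]{Pluriclosed flow on minimal K\"ahler manifolds and collapsing along Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that on a compact K\"ahler manifold with semiample canonical bundle, the normalized pluriclosed flow with arbitrary initial data converges in the Gromov-Hausdorff topology to the completion of the Song-Tian metric on the canonical model. This determines the limit of the flow on every minimal K\"ahler surface of positive Kodaira dimension, including elliptic fibrations with singular fibers.
\end{abstract}


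\maketitle

\section{Introduction}

Let $(M^{2n},J)$ be a compact connected complex manifold. A Hermitian metric $g$ with fundamental form $\gw$ is \emph{pluriclosed} when $\del\delb\gw=0$. A family of such metrics solves the \emph{normalized pluriclosed flow} if
\begin{align} \label{f:PCF}
\frac{\del}{\del t}\gw=-\rho_B^{1,1}-\gw,
\end{align}
where $\rho_B$ is the Ricci form of the Bismut connection. The equation without the last term was introduced by Streets-Tian \cite{PCF}, and the solutions of (\ref{f:PCF}) are the blowdowns $e^{-t}\gw(e^t-1)$ of its solutions. For K\"ahler initial data (\ref{f:PCF}) is the normalized K\"ahler-Ricci flow. In the geometrization program of \cite{SG} one expects that, on a K\"ahler surface, the non-K\"ahler solutions have the same limits as the K\"ahler ones.

For K\"ahler-Ricci flow these limits are known when $K_M$ is semiample. In this case pluricanonical forms define a map $\pi:M\to X$ with connected fibers onto the canonical model, a normal projective variety whose dimension $m$ is the Kodaira dimension of $M$. Let $X^{\circ}$ be the set of smooth points of $X$ which are regular values of $\pi$, and let $M^{\circ}=\pi^{-1}(X^{\circ})$. There is a canonical K\"ahler metric $\gw_{\can}$ on $X^{\circ}$. It is K\"ahler-Einstein if $m=n$ \cite{Tsuji,TZ}, and is the twisted K\"ahler-Einstein metric of Song-Tian \cite{ST07,ST12} if $0<m<n$. The flow converges to $\pi^*\gw_{\can}$ locally uniformly on $M^{\circ}$ \cite{TWY}. Gromov-Hausdorff convergence was shown in various cases in \cite{GSW,Wang,STZ}, and in general in the recent preprint \cite{LTZ}.

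Much less is known for pluriclosed flow, which does not reduce to a scalar equation. Streets \cite{SK} recently proved the maximal existence conjecture on K\"ahler manifolds, so that solutions are immortal when $K_M$ is nef. He also proved convergence in the two extreme cases $c_1(M)<0$ and $c_1(M)=0$. In between, the limit may be singular and the flow may collapse. Here the closest result is that of \cite{RYM}, which gives Gromov-Hausdorff convergence to the base for \emph{invariant} metrics on principal $T^2$ bundles over Riemann surfaces, K\"ahler or not, through a reduction to Ricci-Yang-Mills flow. Further existence results on fibrations appear in \cite{GFJS,FSV}, and a conditional collapsing result on Oeljeklaus-Toma manifolds in \cite{SW}.

Our main result treats every K\"ahler manifold with semiample canonical bundle and positive Kodaira dimension. It assumes no symmetry and places no restriction on the singular fibers. We write $d_t$ for the distance function of $g_t$, and $d_{\can}$ for that of $(X^{\circ},g_{\can})$.

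\begin{thm} \label{t:main} Let $(M^{2n},J)$ be a compact K\"ahler manifold with semiample canonical bundle and Kodaira dimension $m\geq1$. Given any pluriclosed metric $\gw_0$ on $M$, let $\gw_t$, $t\in[0,\infty)$, be the solution of (\ref{f:PCF}) with this initial condition. As $t\to\infty$:
\begin{enumerate}
\item $\gw_t\to\pi^*\gw_{\can}$ as currents on $M$, and in $L^1_{\mathrm{loc}}(M^{\circ})$.
\item $(M,g_t)$ converges in the Gromov-Hausdorff topology to the metric completion of $(X^{\circ},g_{\can})$, which is compact. Also $d_t(x,x')\to d_{\can}(\pi(x),\pi(x'))$ locally uniformly on $M^{\circ}\times M^{\circ}$.
\item If the general fiber of $\pi$ is a finite quotient of a torus, then $\gw_t\to\pi^*\gw_{\can}$ locally uniformly on $M^{\circ}$.
\item If $m=n$, then $\gw_t\to\pi^*\gw_{\can}$ in $C^{\infty}_{\mathrm{loc}}(M^{\circ})$.
\end{enumerate}
\end{thm}

\begin{rmk} The case $m=0$ is \cite[Theorem 1.3]{SK}. The abundance conjecture predicts that $K_M$ is semiample whenever it is nef, so that these results would cover all immortal solutions on K\"ahler manifolds. We do not use Gromov-Hausdorff convergence of K\"ahler-Ricci flow, and our argument gives another proof of it. We do not obtain the conclusion of (3) for general Calabi-Yau fibers.
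\end{rmk}

\begin{rmk} Our argument is related to a device from \cite{RYM}. There the torsion comes from a connection whose potential solves a linear heat equation. The squared gradient of the potential is a subsolution of the heat equation, up to a forcing term which vanishes for trivial bundles. Its dissipation cancels the torsion terms in the estimate for the conformal factor, and in Perelman's entropy. In our setting, without symmetry, the torsion has a potential $\eta$, a $(1,0)$-form solving a linear heat equation \cite{BI,SK}. Adding the squared norm of a suitable $(1,0)$-form to a scalar curvature quantity gives a monotonicity formula with a free parameter (Proposition \ref{p:monotone}).

One choice of the parameter shows that the scalar potential obeys, along each worldline, the equation of K\"ahler-Ricci flow up to a decaying error. Another shows that the heat flow moves Lipschitz functions by a controlled amount. Together with an auxiliary Monge-Amp\`ere equation, these facts control distances near the singular fibers, where we have no pointwise estimate for the metric.
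\end{rmk}

On minimal surfaces of nonnegative Kodaira dimension the canonical bundle is always semiample, and we obtain the following.

\begin{cor} \label{c:surfaces} Let $(M^4,J)$ be a minimal K\"ahler surface, and let $\gw_t$ be any solution of (\ref{f:PCF}) on $M$.
\begin{enumerate}
\item If $M$ is of general type, then $\gw_t$ converges to the orbifold K\"ahler-Einstein metric of the canonical model, smoothly on compact sets disjoint from the $(-2)$-curves, and globally in the Gromov-Hausdorff topology.
\item If $M$ has Kodaira dimension $1$, then $\gw_t$ converges to the pullback of the Song-Tian metric on the base of the elliptic fibration, locally uniformly away from the singular and multiple fibers. Moreover $(M,g_t)$ converges in the Gromov-Hausdorff topology to the completion of this metric.
\end{enumerate}
\end{cor}

The paper is organized as follows. In \S\ref{s:background} we introduce the potentials, state the results we quote, and prove the monotonicity formula. In \S\ref{s:estimates} we bound the potentials uniformly in time and derive estimates for the heat equation along the flow. In \S\ref{s:convergence} we prove convergence, first of the potentials, then of the distance functions, and finally of the metric tensors.

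\section{Background} \label{s:background}

\subsection{Setup and reduction to potentials}

We assume the hypotheses of Theorem \ref{t:main} throughout. The solution exists on $[0,\infty)$ by \cite[Theorem 1.1]{SK}. Constants $C$ are independent of time and may change from line to line. As the flow is smooth on compact time intervals, it suffices to prove each estimate for large $t$.

We identify a Hermitian tensor $\kappa_{k\bar l}$ with the form $\sqrt{-1}\kappa_{k\bar l}dz^k\wedge d\bar z^l$. We write $\tr=\tr_{g_t}$, $\gD=\tr\ddb$ and $\Box=\del_t-\gD$, and $\N$, $\Nb$ denote the $(1,0)$ and $(0,1)$ parts of the Chern connection. Unless indicated otherwise, squared norms are sums over all components in a $g_t$-unitary frame, and repeated lower indices are summed in such a frame. The Riemannian gradient of a real function satisfies $\brs{dF}^2=2\brs{\del F}^2$. Set
\begin{align*}
T_{ik\bar j}=\del_ig_{k\bar j}-\del_kg_{i\bar j},\qquad \theta_k=g^{\bar ji}T_{ik\bar j},\qquad Q_{k\bar l}=T_{ik\bar j}\overline{T_{il\bar j}}.
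\end{align*}
For a $(1,0)$-form $\ga$ and a tensor $\kappa_{p\bar i}$ we set
\begin{gather*}
(D\ga)_{k\bar l}=\del_{\bar l}\ga_k+\del_k\overline{\ga_l},\qquad \divg\ga=g^{\bar ji}\del_{\bar j}\ga_i,\\
(T\circ\kappa)_k=T_{ik\bar p}\kappa_{p\bar i},\qquad (T^*\ga)_{p\bar i}=\overline{T_{ik\bar p}}\,\ga_k.
\end{gather*}
Then $\IP{T\circ\kappa,\ga}=\IP{\kappa,T^*\ga}$, $\brs{T^*\ga}^2=Q(\ga,\ga)$, and $D(\tfrac12\del F)=\ddb\re F$. By \cite{PCF}, equation (\ref{f:PCF}) takes the two forms
\begin{align} \label{f:flow}
\dot g=D\theta+\ddb\log\det g-g=-S+Q-g,
\end{align}
where $S_{k\bar l}$ is the trace of the Chern curvature in its two form indices. At a point where $g_{i\bar j}=\gd_{ij}$ one has $\divg\theta=(g_{k\bar i,i\bar k}-g_{i\bar i,k\bar k})-\overline{g_{i\bar j,k}}\,T_{ik\bar j}$. The bracket vanishes as $g$ is pluriclosed, and $T$ is skew in $i,k$. Hence
\begin{align} \label{f:det}
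\divg\theta=\tfrac12\brs{T}^2,\qquad \Box\log\det g=\brs{T}^2-n.
\end{align}

Let $P_{t,s}F$ be the value at time $t\geq s$ of the solution of $\Box z=0$ with $z(s)=F$. These operators preserve positivity and constants, and for any smooth $z$,
\begin{align} \label{f:Duhamel}
z(t)=P_{t,s}z(s)+\int_s^tP_{t,r}(\Box z)\,dr.
\end{align}
We also need a heat operator on $(1,0)$-forms. Define
\begin{align*}
(L\ga)_k=g^{\bar ji}\del_{\bar j}(\del_i\ga_k-\del_k\ga_i)+\del_k\divg\ga,\qquad \LL=\del_t-L+1.
\end{align*}
Note that $\LL\del F=\del(\Box+1)F$. Expanding the last term of $L$, and writing $\gD=g^{\bar ji}\N_i\N_{\bar j}$ on forms, gives $L\ga=\gD\ga+T\circ\Nb\ga$.

The next two lemmas are forms of the reduction in \cite{BI,SK}.

\begin{lemma} \label{l:Bochner} For any family of $(1,0)$-forms $\ga$,
\begin{align*}
(\Box+1)\brs{\ga}^2=-\brs{\N\ga}^2-\brs{\Nb\ga-T^*\ga}^2+2\re\IP{\LL\ga,\ga}.
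\end{align*}
\begin{proof} Commuting derivatives and using (\ref{f:flow}),
\begin{align*}
\gD\brs{\ga}^2=&\ \brs{\N\ga}^2+\brs{\Nb\ga}^2+2\re\IP{\gD\ga,\ga}+S(\ga,\ga),\\
\del_t\brs{\ga}^2=&\ 2\re\IP{\dot\ga,\ga}+S(\ga,\ga)-\brs{T^*\ga}^2+\brs{\ga}^2.
\end{align*}
Subtract, substitute $\dot\ga-\gD\ga=\LL\ga-\ga+T\circ\Nb\ga$, and complete the square.
\end{proof}
\end{lemma}

Suppose $\pi:M\to X\subset\mathbb{CP}^N$ is defined by the sections of $lK_M$, and let $\chi=l^{-1}\pi^*\gw_{FS}$. These sections determine a volume form $\Omega$ with $\ddb\log\Omega=\chi$, and we write $\|F\|_1=\int_M\brs{F}\Omega$. By \cite[Lemma 2.1]{SK} the Aeppli class of $\gw_0$ contains a K\"ahler metric $h$, so $\gw_0=\gw_h+D\eta_0$ for some $\eta_0$. Define the K\"ahler metrics
\begin{align*}
\hat\gw_t=e^{-t}\gw_h+(1-e^{-t})\chi.
\end{align*}
Since $\chi^{m+1}=0$ and $\chi^m\neq0$, the quantity $e^{(n-m)t}\int_M\hat\gw_t^n$ lies between two positive constants.

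\begin{lemma} \label{l:reduction} There are $(1,0)$-forms $\eta_t$ and real functions $f_t$, with initial values $\eta_0$ and $0$, such that $\gw=\hat\gw+D\eta+\ddb f$ and
\begin{align*}
\LL\eta=0,\qquad(\Box+1)f=\log\frac{e^{(n-m)t}\gw^n}{\Omega}-n+\tr\hat\gw.
\end{align*}
Moreover $T_{ik\bar j}=\del_{\bar j}\gb_{ik}$, where $\gb_{ik}=\del_i\eta_k-\del_k\eta_i$, and $L\eta=\theta+\del\divg\eta$.
\begin{proof} Let $\gamma$ solve the ODE $\dot\gamma+\gamma=\theta+\frac12\del\log(\gw^n/\Omega)$ with initial value $\eta_0$. By (\ref{f:flow}), $\gw=\hat\gw+D\gamma$. As $\hat\gw$ is closed, $T_{ik\bar j}=\del_{\bar j}(\del_i\gamma_k-\del_k\gamma_i)$, so $L\gamma=\theta+\del\divg\gamma$. Let $F$ be the complex-valued solution of
\begin{align*}
(\Box+1)F=\log\frac{e^{(n-m)t}\gw^n}{\Omega}-2\divg\gamma,\qquad F(0)=0.
\end{align*}
Then $\LL\gamma=\frac12\del(\Box+1)F$. Since $2\re\divg\gamma=n-\tr\hat\gw$, the pair $\eta=\gamma-\frac12\del F$, $f=\re F$ has all the stated properties.
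\end{proof}
\end{lemma}

\subsection{K\"ahler-Ricci flow and regularity}

We compare $\gw_t$ with the normalized K\"ahler-Ricci flow starting at $\gw_h$. This is $\til\gw_t=\hat\gw_t+\ddb\varphi$, where
\begin{align*}
\dot\varphi+\varphi=\log\frac{e^{(n-m)t}\til\gw^n}{\Omega},\qquad\varphi(0)=0.
\end{align*}
We often regard functions and forms on $X$ as objects on $M$ by pullback.

\begin{thm} \label{t:KRF} There is a continuous function $\psi$ on $X$, smooth on $X^{\circ}$, with $\gw_{\can}=\chi+\ddb\psi$, such that the following hold.
\begin{enumerate}
\item $\brs{\varphi}+\brs{\dot\varphi}\leq C$ on $M\times[0,\infty)$.
\item $\varphi\to\psi$ and $\dot\varphi\to0$ locally uniformly on $M^{\circ}$.
\item Given $\eps>0$ and a compact set in $M^{\circ}$, for all large $t$ one has on this set
\begin{align*}
(1+\eps)^{-1}\gw_{\can}\leq\til\gw_t\leq\gw_{\can}+\eps\gw_h.
\end{align*}
\item If $m=n$, or if the general fiber is a finite quotient of a torus, then the curvature of $\til\gw_t$ is bounded on compact subsets of $M^{\circ}$, uniformly in $t$.
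\end{enumerate}
\end{thm}

\noindent For the construction and continuity of $\psi$ see \cite{ST12,DZ}, and for item (1) see \cite{Zhang,ST16}. If $m=n$ the other items follow from the smooth convergence on $M^{\circ}$ proved in \cite{Tsuji,TZ}. If $m<n$, items (2) and (3) are proved in \cite[\S3]{TWY}, and item (4) in \cite{FZ,HT,ToZ}. See also the exposition in \cite[\S5]{KAWA}.

\begin{thm}[\cite{Yau,EGZ,DP}] \label{t:EGZ} Let $t\geq1$, and let $G\geq1$ be smooth with $\int_MG^2\Omega\leq A$. There is a smooth function $b$ with $\hat\gw_t+\ddb b>0$ and
\begin{align*}
(\hat\gw_t+\ddb b)^n=\frac{\int_M\hat\gw_t^n}{\int_MG\,\Omega}\,G\,\Omega,
\end{align*}
such that $\brs{b}\leq C(A)$, with a constant independent of $t$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{JS}}] \label{t:JS} Let $g$ solve the unnormalized pluriclosed flow on $U\times[0,1]$, where $U$ is a coordinate ball. Suppose $\gb$ is a $(2,0)$-form with $T_{ik\bar j}=\del_{\bar j}\gb_{ik}$ and $\dot\gb=\del\theta$. Then a bound for $\gb$, together with upper and lower bounds for $g$ by the Euclidean metric, gives bounds for all derivatives of $g$ on compact subsets of $U\times(0,1]$.
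\end{thm}

\subsection{Monotonicity formula}

The function $\phi$ below is a normalized form of the dilaton of \cite{Scal}; see also \cite{SW}.

\begin{defn} Let $\phi\geq0$ solve $(\Box+1)\phi=\brs{T}^2$ with $\phi(0)=0$, and set
\begin{gather*}
u=\log\frac{e^{(n-m)t}\gw^n}{\Omega}-\phi,\qquad v=u-f,\qquad\zeta=\theta+\tfrac12\del\phi-\eta,\\
p=\tr(\dot g-D\zeta),\qquad q=\tr D\eta-\phi.
\end{gather*}
\end{defn}

For the K\"ahler-Ricci flow itself, with $\eta_0=0$, one has $f=\varphi$, $v=\dot\varphi$ and $q=0$, while $-p-n$ is the scalar curvature.

\begin{lemma} \label{l:evolution} One has
\begin{gather}
\Box u=\tr\chi-m+\phi,\qquad\Box f=v+\phi-n+\tr\hat\gw, \label{f:uf}\\
\dot v+v=p+n-m,\qquad\dot f=v-q, \label{f:ODE}\\
\LL\zeta=-T\circ\dot g,\qquad(\Box+1)p=-\IP{\dot g,\dot g-D\zeta},\qquad(\Box+1)q=-\IP{\dot g,D\eta}. \label{f:pq}
\end{gather}
\begin{proof} Equations (\ref{f:uf}) follow from (\ref{f:det}) and Lemma \ref{l:reduction}. Since $\gD f=n-\tr\hat\gw-\tr D\eta$, the second one gives $\dot f=v-q$. By (\ref{f:flow}) and Lemma \ref{l:reduction},
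\begin{align*}
\sigma:=\dot g-D\zeta=\chi-\hat\gw+\ddb v=e^{-t}(\chi-\gw_h)+\ddb v.
\end{align*}
Subtracting the equations (\ref{f:uf}) now yields $\dot v+v=\tr\sigma+n-m$. It follows that $\dot\sigma+\sigma=\ddb p$, and differentiating $p=\tr\sigma$ gives the equation for $p$.

Next, $(\del_t+1)D\eta=DL\eta=D\theta+\ddb\tr D\eta$. Tracing and using (\ref{f:det}),
\begin{align*}
(\Box+1)\tr D\eta=\brs{T}^2-\IP{\dot g,D\eta},
\end{align*}
which is the equation for $q$. Finally, (\ref{f:flow}) gives $(\del_t+1)T_{ik\bar j}=\del_{\bar j}(\del_i\theta_k-\del_k\theta_i)$. Tracing this,
\begin{align*}
\LL\theta=-\del\divg\theta-T\circ\dot g=-\tfrac12\del\brs{T}^2-T\circ\dot g.
\end{align*}
As $\LL\del\phi=\del\brs{T}^2$ and $\LL\eta=0$, the equation for $\zeta$ follows.
\end{proof}
\end{lemma}

\begin{defn} A pair $(\ga,r)$, consisting of a $(1,0)$-form and a real function defined on some time interval, is \emph{admissible} if $\LL\ga=0$ and $(\Box+1)r=-\IP{\dot g,D\ga}$.
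\end{defn}

Admissible pairs form a real vector space. It contains $(\eta,q)$, and it contains $(\frac12\del G,\gD G)$ whenever $G$ is a real solution of $(\Box+1)G=0$. The following identity is a relative of the weighted scalar curvature monotonicity of \cite{Scal}.

\begin{prop} \label{p:monotone} If $(\ga,r)$ is admissible and $\xi=\zeta-\ga$, then
\begin{align*}
(\Box+1)\left(p+r+\brs{\xi}^2\right)=-\brs{\N\xi}^2-\brs{\dot g-\Nb\xi+T^*\xi}^2\leq0.
\end{align*}
\begin{proof} By (\ref{f:pq}) and Lemma \ref{l:Bochner},
\begin{align*}
(\Box+1)(p+r)=&\ -\IP{\dot g,\dot g-D\xi}=-\brs{\dot g}^2+2\re\IP{\dot g,\Nb\xi},\\
(\Box+1)\brs{\xi}^2=&\ -\brs{\N\xi}^2-\brs{\Nb\xi-T^*\xi}^2-2\re\IP{\dot g,T^*\xi}.
\end{align*}
Adding these gives the result.
\end{proof}
\end{prop}

\section{A priori estimates} \label{s:estimates}

\subsection{Maximum principles}

\begin{prop} \label{p:decay} One has $\brs{\eta}^2+\brs{\gb}^2+\phi\leq Ce^{-t}$.
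\begin{proof} Lemma \ref{l:Bochner} gives $(\Box+1)\brs{\eta}^2\leq-\brs{\N\eta}^2$, hence $\brs{\eta}^2\leq Ce^{-t}$. By Lemma \ref{l:reduction}, $\dot\gb+\gb=\del\theta$. Differentiating $\theta_k=g^{\bar ji}\del_{\bar j}\gb_{ik}$ and using $\del\gb=0$ gives
\begin{align*}
(\del\theta-\gD\gb)_{lk}=T_{il\bar p}T_{pk\bar i}-T_{ik\bar p}T_{pl\bar i}=0.
\end{align*}
Computing as in Lemma \ref{l:Bochner}, and using $Q\geq0$, we obtain $\Box\brs{\gb}^2\leq-\brs{\Nb\gb}^2=-\brs{T}^2$ (cf. \cite{BI,SK}). Since $\gb_{ik}=\N_i\eta_k-\N_k\eta_i+T_{ik\bar p}\eta_p$, we have $\brs{\gb}^2\leq8\brs{\N\eta}^2+2\brs{T}^2\brs{\eta}^2$. Therefore
\begin{align*}
(\Box+1)\left(\phi+2\brs{\gb}^2+16\brs{\eta}^2\right)\leq\left(4\brs{\eta}^2-1\right)\brs{T}^2,
\end{align*}
which is nonpositive for large $t$. The maximum principle completes the proof.
\end{proof}
\end{prop}

\begin{prop} \label{p:scalar} There is a constant $C_1$ such that $\RR:=C_1-v-\dot v$ satisfies
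\begin{align*}
\RR\geq1+\brs{\zeta}^2,\qquad\brs{q}\leq e^{-t/2}\RR.
\end{align*}
In particular $v\leq C$ and $\dot u\leq C$.
\begin{proof} Apply Proposition \ref{p:monotone} to $(\gl\eta,\gl q)$, $\gl\in\mathbb R$. The maximum principle gives, with $C$ independent of $\gl$,
\begin{align} \label{f:lambda}
p+\gl q+\brs{\zeta-\gl\eta}^2\leq C(1+\gl^2)e^{-t}.
\end{align}
By (\ref{f:ODE}), $\RR$ differs from $-p$ by a constant. Taking $\gl=0$ and $\gl=\pm e^{t/2}$ at time $t$ proves the two inequalities. Then $\dot v+v\leq C_1$, so $v\leq C$, and $\dot u=C_1-\RR-q\leq C_1$.
\end{proof}
\end{prop}

We also record the Schwarz lemma for pluriclosed flow \cite[Lemma 6.2]{BI}.

\begin{lemma} \label{l:Schwarz} Let $\Phi$ be a holomorphic map from an open subset of $M$ to a manifold with a family of K\"ahler metrics $k_t$. Suppose the curvature of $k_t$ and $\brs{\dot k}_{k}$ are uniformly bounded. Then $\Lambda=\tr\Phi^*k$ satisfies $\Box\log\Lambda\leq C(1+\Lambda)$ wherever it is positive.
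\begin{proof} The computation of Lemma \ref{l:Bochner}, applied to the holomorphic section $\del\Phi$, gives
\begin{align*}
\Box\Lambda\leq-\brs{\N\del\Phi}^2+C(\Lambda+\Lambda^2).
\end{align*}
Now use $\brs{\del\Lambda}^2\leq\Lambda\brs{\N\del\Phi}^2$.
\end{proof}
\end{lemma}

\subsection{Bounds for the potential}

Let $\gl_1,\dots,\gl_n$ be the eigenvalues of $\til g$ with respect to $g$, and set
\begin{align*}
E=\sum_i\left(\gl_i-1-\log\gl_i\right),\qquad\til E=\sum_i\left(\gl_i^{-1}-1+\log\gl_i\right).
\end{align*}
Both are nonnegative, and for every $\eps>0$ there is $C_{\eps}$ with
\begin{align} \label{f:eigen}
\brs{\gl_i-1}\leq\eps+C_{\eps}E,\qquad\brs{\gl_i^{-1}-1}\leq\eps+C_{\eps}\til E.
\end{align}
By Lemma \ref{l:reduction}, the function $w=f-\varphi$ satisfies
\begin{align} \label{f:w}
(\Box+1)w=E,\qquad w(0)=0.
\end{align}
Thus $w\geq0$, and $f\geq-C$ by Theorem \ref{t:KRF}.

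\begin{lemma} \label{l:prelim} One has $u\geq-f-C$, $\int_M\gw^n\leq\int_M\hat\gw^n$, $\|f\|_1\leq C$, and
\begin{align*}
\sup_{M\times[0,t]}f\leq C\Big(1+\sup_{M\times[0,t]}u_+\Big).
\end{align*}
\begin{proof} Since $\gl\geq2\log\gl$, we have $E\geq\sum\log\gl_i-n\geq-u-C$, by Theorem \ref{t:KRF}(1) and the bound on $\phi$. Then (\ref{f:uf}) and (\ref{f:w}) give $\Box(u+w)\geq-(u+w)-C$. Hence $u+w\geq-C$, which is the first claim. Equivalently, $v\geq-2f-C$.

For the volume bound (cf. \cite[Lemma 2.2]{SK}), let $\tau=-\sqrt{-1}\del\eta$. The form $\gw+\tau+\bar\tau$ is closed and cohomologous to $\hat\gw$. Its top power is $\gw^n$ plus positive multiples of the nonnegative forms $\gw^{n-2j}\wedge\tau^j\wedge\bar\tau^j$, and the bound follows. In particular $\int_Me^u\Omega\leq C$, and so $\int_Mu\,\Omega\leq C$.

Now let $f^*=f+e^{-t/2}v$. By (\ref{f:ODE}) and Proposition \ref{p:scalar},
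\begin{align*}
(\del_t+1)f^*=u-q+e^{-t/2}\left(C_1-\RR-\tfrac12v\right)\leq u+e^{-t/2}\left(C_1-\tfrac12v\right).
\end{align*}
Suppose $e^{-t/2}\leq\frac14$. Using $v\geq-2f-C$ and $f\geq-C$, we get $-C\leq f\leq2f^*+C$ and $-v\leq4f^*+C$. Therefore $\del_tf^*+\frac12f^*\leq u+C$. Integrating this in time gives the last claim. Integrating it over $M$ and in time gives $\|f\|_1\leq C$.
\end{proof}
\end{lemma}

The next lemma is a weak form of \cite[Proposition 2.6]{SK}. Since $\eta$ decays, it follows from Yau's integration by parts.

\begin{lemma} \label{l:exp} For each $A\geq1$ there is $C_A$ such that $\int_Me^{Af}\Omega\leq C_A$ for all $t$.
\begin{proof} We have $\tr_hg=\tr_h\hat g+2\re\divg_h\eta+\gD_hf$. Multiply by $e^{Af}$ and integrate with respect to $\gw_h^n$. As $\brs{\eta}_h^2\leq\brs{\eta}^2\tr_hg$, this gives
\begin{align*}
\int_Me^{Af}\left(\tr_hg+A\brs{\del f}_h^2\right)\gw_h^n\leq\int_Me^{Af}\left(C+\tfrac A2\brs{\del f}_h^2+2A\brs{\eta}^2\tr_hg\right)\gw_h^n.
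\end{align*}
For large $t$ we have $2A\brs{\eta}^2\leq1$. The Sobolev inequality of $h$ then shows that $G=e^{Af/2}$ satisfies $\|G\|_{L^r}\leq C_A\|G\|_{L^2}$ for some fixed $r>2$. By Lemma \ref{l:prelim} the set $\{f\geq a\}$ has measure at most $C/a$, so
\begin{align*}
\|G\|_{L^2}^2\leq Ce^{Aa}+(C/a)^{1-2/r}\|G\|_{L^r}^2.
\end{align*}
Choosing $a$ large absorbs the last term.
\end{proof}
\end{lemma}

Next we show that the heat kernel, averaged in time, gives little weight to sets of small measure. The use of an auxiliary Monge-Amp\`ere equation for this purpose is in the spirit of \cite{GPSS}.

\begin{lemma} \label{l:occupation} Suppose $t\geq2$, $B\geq1$, and $\brs{f}+\brs{u}\leq B$ on $M\times[t-1,t]$. Then for every continuous $F:M\to[0,1]$,
\begin{align*}
\int_{t-1}^tP_{t,s}F\,ds\leq e^{CB}\|F\|_1^{\frac1{2n}}.
\end{align*}
\begin{proof} We may assume $F$ is smooth and $\eps=\|F\|_1>0$. The function $G=1+\eps^{-1/2}F^n$ is bounded in $L^2$ independently of $F$. Let $b$ be given by Theorem \ref{t:EGZ}, so that $\brs{b}\leq C$. For $s\in[t-1,t]$ we have $\hat\gw_t\leq2\hat\gw_s$ and $\gw_s^n\leq Ce^Be^{-(n-m)t}\Omega$. By the arithmetic-geometric mean inequality, at time $s$,
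\begin{align*}
2\tr\hat\gw_s+\gD b\geq\tr(\hat\gw_t+\ddb b)\geq C^{-1}e^{-B}\eps^{-\frac1{2n}}F.
\end{align*}
Together with (\ref{f:uf}) this gives $\Box(2f-b)\geq C^{-1}e^{-B}\eps^{-1/2n}F-CB$. Now apply (\ref{f:Duhamel}).
\end{proof}
\end{lemma}

\begin{prop} \label{p:bounded} For all $x\in M$ and $t\geq0$,
\begin{align*}
\brs{f}+\brs{u}+\tr\chi\leq C,\qquad\int_t^{t+1}\RR(x,s)\,ds\leq C.
\end{align*}
\begin{proof} Fix $t$ and let $B=1+\sup_{M\times[0,t]}u_+$. By Lemma \ref{l:prelim}, $\brs{f}+\brs{u}\leq CB$ on $M\times[0,t]$. By Lemma \ref{l:Schwarz} and (\ref{f:uf}), for a large fixed constant $a$,
\begin{align*}
\Box(\log\tr\chi-au)\leq-\tr\chi+C.
\end{align*}
Hence $\tr\chi\leq e^{CB}$ on $M\times[0,t]$. As $\RR=C_1-v-\dot v$, it only remains to bound $B$.

We may assume that $t\geq2$, $B\geq6$, and $u(x,t)=B-1$ for some $x$. By Proposition \ref{p:scalar} there is $C_2$ with $u(\cdot,s)\leq f(\cdot,t-1)+C_2$ for $s\in[t-1,t]$. Let
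\begin{align*}
F=\min\left\{1,\left(f(\cdot,t-1)+C_2+1-\tfrac B2\right)_+\right\}.
\end{align*}
Then $F=1$ wherever $u(\cdot,s)\geq B/2$, and $\|F\|_1\leq C_Ae^{-AB/2}$ by Lemma \ref{l:exp}. Choose a smooth convex function $\Psi$ vanishing on $(-\infty,B/2]$, with $0\leq\Psi'\leq1$ and $\Psi(B-1)\geq1$. The function $z=(s-t+1)\Psi(u)$ vanishes at $s=t-1$, and $\Box z\leq e^{CB}F$ by (\ref{f:uf}). By (\ref{f:Duhamel}) and Lemma \ref{l:occupation},
\begin{align*}
1\leq z(x,t)\leq e^{CB}\left(C_Ae^{-AB/2}\right)^{\frac1{2n}}.
\end{align*}
The constant $C$ does not depend on $A$, so a large choice of $A$ bounds $B$.
\end{proof}
\end{prop}

\subsection{Estimates for the heat flow}

For Ricci flows with bounded scalar curvature, a pointwise bound for the time derivative of solutions to the heat equation was used by Bamler-Zhang \cite{BZ} to control distances. Proposition \ref{p:monotone} gives an analogue in our setting, which needs only the time integral of $\RR$.

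\begin{prop} \label{p:heat} Let $F$ be smooth and $0\leq t-s\leq1$. Then
\begin{align*}
\brs{dP_{t,s}F}^2_{g_t}\leq e^{t-s}P_{t,s}\brs{dF}^2_{g_s},\qquad\brs{P_{t,s}F-F}\leq C\sqrt{t-s}\,\sup_M\brs{dF}_{g_s}.
\end{align*}
\begin{proof} Let $\tau=t-s$ and $G=e^{-\tau}P_{t,s}F$, so that $(\Box+1)G=0$. By Lemma \ref{l:Bochner},
\begin{align*}
\DD_G:=-(\Box+1)\brs{\del G}^2=\brs{\N\del G}^2+\brs{\Nb\del G-T^*\del G}^2\geq0,
\end{align*}
which gives the first claim. For the second we normalize so that $\brs{\del F}\leq1$, and then $\brs{\del G}\leq1$. Set
\begin{align*}
\DD=-(\Box+1)\left(p+\brs{\zeta}^2\right)\geq0,\qquad Y=\gD G-\re\IP{\zeta,\del G}.
\end{align*}
Proposition \ref{p:monotone}, applied to the pairs $\pm\gl(\frac12\del G,\gD G)$ with $\gl>0$, gives
\begin{align} \label{f:Y1}
\brs{(\Box+1)Y}\leq\gl^{-1}\DD+\tfrac{\gl}{4}\DD_G.
\end{align}
The trace of $\Nb\del G-T^*\del G$ is $\gD G-\IP{\del G,\theta}$. Using the definition of $\zeta$, we also get
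\begin{align} \label{f:Y2}
\brs{Y}^2\leq C\left(\DD_G+\brs{T}^2+\brs{\del\phi}^2+1\right).
\end{align}

For a function $z$ on spacetime write $I[z]=\int_s^te^{r-t}P_{t,r}z(r)\,dr$, so that $I[(\Box+1)z]=z(t)-e^{-\tau}P_{t,s}z(s)$. Thus $I[\DD_G]\leq1$, and by (\ref{f:lambda}),
\begin{align*}
I[\DD]\leq C-p(t)\leq C\RR(t).
\end{align*}
For a large constant $a$ one has $\Box(a\phi-\phi^2)\geq\brs{T}^2+\brs{\del\phi}^2-C$, and hence $I[\brs{T}^2+\brs{\del\phi}^2]\leq C$. By (\ref{f:Y2}) and the Cauchy-Schwarz inequality, $I[\brs{Y}]\leq C\sqrt{\tau}$. We apply the formula for $I$ to $z=(r-s)Y$, and use (\ref{f:Y1}) with $\gl=\tau^{-1/2}$, to obtain
\begin{align*}
\tau\brs{Y(t)}\leq I[\brs{Y}]+\tau I[\brs{(\Box+1)Y}]\leq C\left(\tau^{1/2}+\tau^{3/2}\RR(t)\right).
\end{align*}
Since $\brs{\zeta}\leq\sqrt{\RR}\leq\tau^{-1/2}+\tau^{1/2}\RR$, it follows that
\begin{align*}
\brs{\del_tP_{t,s}F}=e^{\tau}\brs{\gD G}\leq C\left(\tau^{-1/2}+\tau^{1/2}\RR\right).
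\end{align*}
Integrating in $t$ at a fixed point of $M$, and using Proposition \ref{p:bounded}, finishes the proof.
\end{proof}
\end{prop}

For $0<\gd\leq1$ and $t\geq2$ define the averaging operator
\begin{align*}
\Av_{t,\gd}F=\frac1{\gd}\int_{t-\gd}^tP_{t,s}F\,ds.
\end{align*}

\begin{lemma} \label{l:average} The following hold.
\begin{enumerate}
\item If $F$ is continuous and $\brs{F}\leq1$, then $\brs{\Av_{t,\gd}F}\leq C\gd^{-1}\|F\|_1^{1/2n}$.
\item If $G$ is continuous on $X$, then $P_{t,s}G\to G$ as $t-s\to0$, uniformly on $M$ and uniformly in $t$.
\item If $F$ is $1$-Lipschitz for $g_t$, then $\brs{\Av_{t+\gd,\gd}F-F}\leq C\sqrt{\gd}$.
\end{enumerate}
\begin{proof} Item (1) is Lemma \ref{l:occupation} combined with Proposition \ref{p:bounded}. For item (2), by uniform approximation we may assume that $G$ is the restriction of a smooth function on $\mathbb{CP}^N$. Then $\brs{\gD G}\leq C_G\tr\chi\leq C_G$, and (\ref{f:Duhamel}) applies. For item (3) we may assume $F$ is smooth. For $s\in[t,t+\gd]$, Proposition \ref{p:heat} shows that $P_{t+\gd,t}F=P_{t+\gd,s}P_{s,t}F$ is within $C\sqrt{\gd}$ of both $F$ and $P_{t+\gd,s}F$. Now average over $s$.
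\end{proof}
\end{lemma}

\section{Convergence} \label{s:convergence}

\subsection{The potentials}

\begin{prop} \label{p:potential} As $t\to\infty$, the functions $u$, $f$, $\varphi$ and $\varphi+\dot\varphi$ converge to $\psi$ uniformly on $M$. Furthermore
\begin{align*}
\sup_M\int_{t-1}^tP_{t,s}E\,ds\to0,\qquad\|\til E\|_1\to0.
\end{align*}
\begin{proof} By Propositions \ref{p:scalar} and \ref{p:bounded}, $\int_t^{t+1}\brs{q}ds\leq Ce^{-t/2}$ at each point of $M$. As $\dot f+f=u-q$, this gives
\begin{align} \label{f:fformula}
f(t)=\int_0^te^{s-t}u(s)\,ds+O(e^{-t/2}).
\end{align}

We first prove convergence in $L^1$. Let $\mu=e^{\psi}\Omega$. By Lemma \ref{l:prelim} and Theorem \ref{t:KRF},
\begin{align*}
\int_M(1+u-\psi)\,\mu\leq\int_Me^u\Omega\leq e^{(n-m)t}\int_M\til\gw^n=\int_Me^{\varphi+\dot\varphi}\Omega\to\int_M\mu.
\end{align*}
Hence $\limsup\int_M(f-\psi)\mu\leq0$ by (\ref{f:fformula}). Since $f\geq\varphi$ and $\varphi\to\psi$ in $L^1$, we get $f\to\psi$ in $L^1$. Now $v$ is bounded, so $\dot v\leq C$, and $\dot f=v-q$. For $0<\gd\leq1$ this yields
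\begin{align*}
\frac{f(t+\gd)-f(t)}{\gd}-C\gd-\frac{Ce^{-t/2}}{\gd}\leq v(t)\leq\frac{f(t)-f(t-\gd)}{\gd}+C\gd+\frac{Ce^{-t/2}}{\gd}.
\end{align*}
Letting $t\to\infty$ and then $\gd\to0$ shows that $v\to0$ in $L^1$. Thus $u\to\psi$ in $L^1$.

Next we improve this to uniform convergence. For $s\in[t-\gd,t]$ we have $\brs{u(t)-P_{t,s}u(s)}\leq C\gd$, because $\brs{\Box u}\leq C$. We also have $u(t)-C\gd\leq u(s)\leq u(t-\gd)+C\gd$, because $\dot u\leq C$. Averaging over $s$,
\begin{align*}
\Av_{t,\gd}\big(u(t)\big)-C\gd\leq u(t)\leq\Av_{t,\gd}\big(u(t-\gd)\big)+C\gd.
\end{align*}
By Lemma \ref{l:average}(1), for fixed $\gd$ both averages differ from $\Av_{t,\gd}\psi$ by a quantity tending to zero uniformly as $t\to\infty$. Lemma \ref{l:average}(2) then shows that $u\to\psi$ uniformly, and (\ref{f:fformula}) gives the same for $f$. Applying this result to the solution $\til\gw_t$ gives the claims for $\varphi$ and $\varphi+\dot\varphi$.

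In particular $w\to0$ uniformly, and the claim for $E$ follows from (\ref{f:w}) and (\ref{f:Duhamel}). Finally $\log(\gw^n/\til\gw^n)=u+\phi-\varphi-\dot\varphi\to0$ uniformly, while $\int_M\gw\wedge\til\gw^{n-1}=\int_M\til\gw^n$ by Stokes' theorem. Therefore
\begin{align*}
e^{(n-m)t}\int_M\til E\,\til\gw^n=-e^{(n-m)t}\int_M\log\frac{\gw^n}{\til\gw^n}\,\til\gw^n\to0.
\end{align*}
Since $e^{(n-m)t}\til\gw^n\geq C^{-1}\Omega$, the proof is complete.
\end{proof}
\end{prop}

\subsection{The distance functions}

We first show that no point stays far from the regular part.

\begin{prop} \label{p:dense} For each $\eps\in(0,1)$ there is a compact set $\KK\subset M^{\circ}$ which is $\eps$-dense in $(M,d_t)$ for all $t\geq2$.
\begin{proof} The function $F=\min\{d_t(\cdot,\KK),1\}$ is $1$-Lipschitz and vanishes on $\KK$. By items (1) and (3) of Lemma \ref{l:average},
\begin{align*}
F\leq C\sqrt{\gd}+C\gd^{-1}\Big(\int_{M\setminus\KK}\Omega\Big)^{\frac1{2n}}.
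\end{align*}
Since $M\setminus M^{\circ}$ has measure zero, we can make this less than $\eps$ by choosing first $\gd$ and then $\KK$.
\end{proof}
\end{prop}

For the rest of this subsection fix sequences $t_k\to\infty$, $x_k\to x\in M^{\circ}$ and $x_k'\to x'\in M^{\circ}$, and let $\ell=d_{\can}(\pi(x),\pi(x'))$. Fix also a continuous function $\rho_0:X\to[0,1]$, compactly supported in $X^{\circ}$, which equals $1$ near $\pi(x)$ and $\pi(x')$.

\begin{prop} \label{p:upper} One has $\limsup d_{t_k}(x_k,x_k')\leq\ell$.
\begin{proof} After passing to a subsequence, we may assume that the upper limit is a limit. Let $F_k=\min\{d_{t_k}(x_k,\cdot),\ell+1\}$ and $g_{\eps}=\pi^*g_{\can}+\eps h$. By Theorem \ref{t:KRF}(3) and (\ref{f:eigen}), on any compact subset of $M^{\circ}$ and for large $k$,
\begin{align*}
\brs{dF_k}^2_{g_{\eps}}\leq\brs{dF_k}^2_{\til g_{t_k}}\leq1+\eps+C_{\eps}\til E\qquad\text{almost everywhere}.
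\end{align*}
Since $\|\til E\|_1\to0$, a subsequence of $F_k$ converges, in $L^1$ and weakly in $W^{1,2}_{\mathrm{loc}}(M^{\circ})$, to a function $G$ with $\brs{dG}^2_{g_{\eps}}\leq1+\eps$ for every $\eps>0$. Thus $G$ is locally Lipschitz on $M^{\circ}$. Letting $\eps\to0$, its variation along any path in $M^{\circ}$ is at most the $g_{\can}$-length of the projected path. The map $\pi:M^{\circ}\to X^{\circ}$ is a proper submersion with connected fibers, so $G$ descends to a $1$-Lipschitz function on $(X^{\circ},d_{\can})$.

Now write
\begin{align*}
\brs{F_k-\rho_0G}\leq\rho_0\brs{F_k-G}+(\ell+1)(1-\rho_0),
\end{align*}
and apply $\Av_{t_k+\gd,\gd}$. The contribution of the first term on the right tends to zero as $k\to\infty$, by Lemma \ref{l:average}(1). The functions $\rho_0G$ and $1-\rho_0$ are continuous on $X$, so Lemma \ref{l:average}(2) applies to them, while Lemma \ref{l:average}(3) applies to $F_k$. Letting $k\to\infty$ and then $\gd\to0$, we conclude that $F_k\to G$ uniformly near $x$ and $x'$. Hence $F_k(x_k')=F_k(x_k')-F_k(x_k)\to G(x')-G(x)\leq\ell$, which proves the claim.
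\end{proof}
\end{prop}

For the opposite inequality we must exclude shortcuts through the singular fibers. We will cut off a Lipschitz function near these fibers, and let the heat flow remove the resulting error in its gradient.

\begin{lemma} \label{l:cutoff} There are smooth functions $\rho_j:X^{\circ}\to[0,1]$ with compact support, equal to $1$ on any given compact set for large $j$, such that for each $\gd\in(0,\frac12]$,
\begin{align*}
\lim_{j\to\infty}\ \sup_{t\geq2}\ \sup_M\int_{t-2\gd}^{t-\gd}P_{t,s}\brs{d\rho_j}^2_{g_s}\,ds=0.
\end{align*}
\begin{proof} If $X^{\circ}=X$ take $\rho_j=1$. Otherwise, using homogeneous polynomials of a common degree which cut out $X\setminus X^{\circ}$, we obtain a smooth function $\nu:\mathbb{CP}^N\to[0,1]$ which vanishes exactly on $X\setminus X^{\circ}$ and satisfies $\ddb\log\nu\geq-C\chi$ on $M^{\circ}$. By Proposition \ref{p:bounded}, $\nu_j=\nu^{1/j}$ satisfies $\gD\nu_j\geq-C/j$ on $M^{\circ}$.

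Choose smooth nondecreasing functions $\rho,\Psi:[0,1]\to[0,1]$ as follows. The function $\rho$ equals $0$ on $[0,\frac12]$ and $1$ on $[\frac34,1]$. The function $\Psi$ is convex, vanishes on $[0,\frac14]$, has $\Psi''>0$ on $[\frac12,\frac34]$, and $\Psi(1)=1$. Set $\rho_j=\rho(\nu_j)$ and $\vartheta_j=1-\Psi(\nu_j)$. These are smooth on $M$, we have $\|\vartheta_j\|_1\to0$, and
\begin{align*}
\Box\vartheta_j=\Psi''\brs{\del\nu_j}^2+\Psi'\gD\nu_j\geq C^{-1}\brs{d\rho_j}^2-C/j.
\end{align*}
Apply (\ref{f:Duhamel}) on $[t-2\gd,r]$, where $r\in[t-\gd,t]$, and then apply $P_{t,r}$. This gives
\begin{align*}
\int_{t-2\gd}^{t-\gd}P_{t,s}\brs{d\rho_j}^2ds\leq CP_{t,r}\vartheta_j+C/j.
\end{align*}
Average over $r$ and use Lemma \ref{l:average}(1).
\end{proof}
\end{lemma}

\begin{prop} \label{p:lower} One has $\liminf d_{t_k}(x_k,x_k')\geq\ell$.
\begin{proof} Fix $\eps\in(0,\frac12)$. By smoothing a truncated distance function, choose a bounded smooth function $G$ on $X^{\circ}$ with $\brs{dG}_{g_{\can}}\leq1+\eps$ and $G(x')-G(x)\geq\ell-\eps$. Define
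\begin{align*}
F=\frac1{\gd}\int_{t-2\gd}^{t-\gd}P_{t,s}(\rho_jG)\,ds.
\end{align*}
We choose first $\gd$, then $j$, and then take $t$ large. For large $j$ one has $\brs{\rho_jG-\rho_0G}\leq(1-\rho_0)\sup\brs{G}$. By Lemma \ref{l:average}(2) we can therefore fix $\gd\leq\eps$, independent of $j$ and $t$, so that $\brs{F-G}\leq\eps$ on fixed neighborhoods of $x$ and $x'$.

Apply Theorem \ref{t:KRF}(3) on the support of $\rho_j$, together with (\ref{f:eigen}). For $s$ large depending on $j$ we get
\begin{align*}
\brs{d(\rho_jG)}^2_{g_s}\leq(1+\eps)\rho_j^2\brs{dG}^2_{g_s}+\frac{2}{\eps}G^2\brs{d\rho_j}^2_{g_s}\leq(1+\eps)^5+C_{\eps}E+C_{\eps}\brs{d\rho_j}^2_{g_s},
\end{align*}
where $C_{\eps}$ is independent of $j$. By Proposition \ref{p:heat} and the Cauchy-Schwarz inequality, at every point of $M$,
\begin{align*}
\brs{dF}^2_{g_t}\leq e^{2\eps}\left((1+\eps)^5+\frac{C_{\eps}}{\gd}\int_{t-2\gd}^{t-\gd}P_{t,s}\left(E+\brs{d\rho_j}^2\right)ds\right).
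\end{align*}
By Lemma \ref{l:cutoff} and Proposition \ref{p:potential}, the last term in the bracket is less than $\eps$ once $j$, and then $t$, is large. Thus $F$ is Lipschitz on $(M,g_t)$ with constant $1+C\eps$, where $C$ is an absolute constant. Taking $t=t_k$ gives
\begin{align*}
(1+C\eps)\liminf d_{t_k}(x_k,x_k')\geq\ell-3\eps,
\end{align*}
and we let $\eps\to0$.
\end{proof}
\end{prop}

\subsection{The metric tensors}

\begin{prop} \label{p:local} Suppose the curvature of $\til\gw_t$ is bounded on compact subsets of $M^{\circ}$, uniformly in $t$. Then $E\to0$ locally uniformly on $M^{\circ}$.
\begin{proof} Let $\Lambda=\tr\til\gw$. Since $E=\Lambda-n+\log(\gw^n/\til\gw^n)$, and the last term tends to zero uniformly, it suffices to show that $\limsup\Lambda\leq n$ locally uniformly.

Let $\rho:X^{\circ}\to[0,1]$ be smooth with compact support. Then $\brs{\del\rho}^2+\brs{\gD\rho}\leq C$, since $\tr\chi\leq C$. On the support of $\rho$, Lemma \ref{l:Schwarz} gives $\Box\log\Lambda\leq C(1+\Lambda)$, while (\ref{f:w}) gives $\Box w\geq\Lambda-C$. For a large constant $a$ we obtain
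\begin{align*}
\Box\left(\log(\rho^2\Lambda)-aw\right)\leq-\Lambda+C\rho^{-2}.
\end{align*}
As $w$ is bounded, the maximum principle gives $\rho^2\Lambda\leq C$. Since $\rho$ was arbitrary, $\Lambda$ is bounded on every compact subset of $M^{\circ}$.

It follows that $\Box\Lambda\leq C-\brs{\del\Lambda}^2/\Lambda$ on the support of $\rho$, and hence $\Box(\rho^2\Lambda)\leq C$ on $M$. Averaging (\ref{f:Duhamel}) over $s\in[t-\gd,t]$ and using (\ref{f:eigen}),
\begin{align*}
\rho^2\Lambda(t)\leq C\gd+\frac1{\gd}\int_{t-\gd}^tP_{t,s}(\rho^2\Lambda)\,ds\leq C\gd+n(1+\eps)+\frac{C_{\eps}}{\gd}\int_{t-\gd}^tP_{t,s}E\,ds.
\end{align*}
Let $t\to\infty$, using Proposition \ref{p:potential}, and then let $\gd,\eps\to0$.
\end{proof}
\end{prop}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}] (1) By Stokes' theorem $\int_M\gw\wedge\gw_h^{n-1}\leq C$. Hence Proposition \ref{p:decay} gives $\int_M\brs{\eta}_h^2\,\gw_h^n\leq Ce^{-t}$. As $f\to\psi$ uniformly, Lemma \ref{l:reduction} shows that $\gw_t\to\chi+\ddb\psi$ as currents. Convergence in $L^1_{\mathrm{loc}}(M^{\circ})$ follows from $\|\til E\|_1\to0$, (\ref{f:eigen}), and Theorem \ref{t:KRF}(3).

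(2) Propositions \ref{p:upper} and \ref{p:lower} give the locally uniform convergence of distances. Given $\eps\in(0,1)$, let $\KK$ be as in Proposition \ref{p:dense}. For any $x\in M^{\circ}$,
\begin{align*}
d_{\can}(\pi(x),\pi(\KK))=\lim_{t\to\infty}d_t(x,\KK)\leq\eps.
\end{align*}
Thus the compact set $\pi(\KK)$ is $\eps$-dense in the completion $Z$ of $(X^{\circ},d_{\can})$. Since $\eps$ is arbitrary, $Z$ is compact. The distortion of $\pi:(\KK,d_t)\to(\pi(\KK),d_{\can})$ tends to zero, so $\limsup d_{GH}((M,d_t),Z)\leq2\eps$, and the claim follows.

(3) This follows from Theorem \ref{t:KRF}(3) and (4), Proposition \ref{p:local}, and (\ref{f:eigen}).

(4) The same argument gives locally uniform convergence on $M^{\circ}$, and now the limit is positive definite. So on a coordinate ball compactly contained in $M^{\circ}$, the metrics $g_t$ are uniformly equivalent to the Euclidean metric, and $\gb$ is bounded by Proposition \ref{p:decay}. For each $t_0$, the pair $(1+s)(g,\gb)(t_0+\log(1+s))$, $s\in[0,1]$, satisfies the hypotheses of Theorem \ref{t:JS} with constants independent of $t_0$. The resulting derivative estimates give smooth convergence.
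\end{proof}

\begin{proof}[Proof of Corollary \ref{c:surfaces}] In case (1) the map $\pi$ contracts exactly the $(-2)$-curves, $X$ is an orbifold, and $\gw_{\can}$ is its orbifold K\"ahler-Einstein metric (cf. \cite{GSW}). In case (2) the map $\pi$ is the elliptic fibration, whose general fiber is a torus. Both claims now follow from Theorem \ref{t:main}.
\end{proof}

\end{document}
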